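\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\mf}{\mathfrak}

\begin{document}
\title{Geodesics of invariant K\"ahler metrics on spherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact connected K\"ahler manifold and $K$ a compact Lie group acting on $M$ by holomorphic isometries. We prove that any two $K$-invariant K\"ahler potentials are joined by a smooth geodesic if and only if the $K$-invariant functions on $M$ Poisson commute. For a Hamiltonian action of a connected group, this means that $M$ is spherical. When the condition holds, we construct a Legendre transform which identifies the space of invariant potentials with an open convex set and its geodesics with line segments.
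\end{abstract}
\maketitle

\section{Introduction}

Let $(M,J,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge 1$, on which a compact Lie group $K$ acts by holomorphic isometries. Denote by $\cA$ the algebra of smooth real $K$-invariant functions on $M$ and by
$$\cH=\{\varphi\in\cA \ :\ \omega_\varphi:=\omega+dd^c\varphi>0\}$$
the space of invariant K\"ahler potentials. It carries the Riemannian metric of T.Mabuchi, whose geodesics are given by a homogeneous complex Monge--Amp\`ere equation, see \cite{M}, \cite{S}, \cite{D1}. For trivial $K$, S.Donaldson \cite{D1} asked whether any two potentials are joined by a smooth geodesic. There is always a weak geodesic of class $C^{1,1}$, see \cite{C}, \cite{CTW}. However, L.Lempert and L.Vivas \cite{LV} showed that the answer is negative, and T.Darvas \cite{Da} extended this to all $M$, see also \cite{DL}, \cite{Hu}.

Symmetry can change the answer. D.Guan \cite{Gu} proved that invariant potentials on toric manifolds and toric bundles are joined by smooth geodesics, because the Legendre transform makes the equation linear. Donaldson \cite{D2}, \S 4, proposed to extend the toric theory to {\it multiplicity free} actions, i.e., to those for which

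\medskip
\noindent
(PC) the Poisson bracket of any two functions in $\cA$ is zero.

\medskip
\noindent
For Hamiltonian actions of connected groups, (PC) says that $M$ is a spherical variety of $K^\C$, see \cite{B}, \cite{HW}. T.Delcroix \cite{De} described invariant metrics by convex functions on horosymmetric varieties, a class that includes group compactifications. His description uses a flat slice for the $K$-action, obtained from the Cartan decomposition of a symmetric space. To our knowledge, the existence of smooth geodesics on a general spherical manifold has remained open.

Our purpose is to settle the question for every compact group. We prove that any two points of $\cH$ are joined by a smooth geodesic if and only if (PC) holds, see Theorems \ref{thm:geod} and \ref{thm:no}. Under (PC) we obtain more. There is a Legendre transform mapping $\cH$ isometrically onto an open convex subset of $\cA$, see Theorem \ref{thm:leg}, and the Monge--Amp\`ere equation with invariant boundary values has a smooth solution over any compact bordered Riemann surface. Neither a slice nor any classification is used.

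D.Akhiezer and A.P\"uttmann \cite{AP} show that, in a multiplicity free situation, an antiholomorphic involution compatible with a Weyl involution fixes a family of invariant functions $F_\lambda$ separating the $K$-orbits, and so maps every orbit onto itself. Under (PC), the Hamiltonian flow of an invariant function behaves similarly. Since the flow preserves every orbit, its action on invariant tensors is given by the exponential of a finite matrix. It can therefore be continued to imaginary time in the smooth category, see Lemma \ref{entire}. The interpretation of geodesics as flows in imaginary time goes back to \cite{S} and \cite{D1}; for real analytic data it is developed in \cite{BLU} and \cite{MN}. Preservation of orbits also forces the linearized flow to have imaginary spectrum. This allows us to keep the metric positive by the Phragm\'en--Lindel\"of principle, see Lemma \ref{convex}.

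If (PC) fails, there is an invariant flow with a fixed point having non-zero real exponents, and we show that such a point destroys smoothness. Obstructions located at a fixed point occur in \cite{LV}, \cite{Da} and, for higher derivatives, in \cite{Hu}.

In the last section we return to the setting of \cite{AP}. We restate our criterion in terms of antiholomorphic involutions, see Theorem \ref{thm:sph}, and express the Legendre transform through the functions $F_\lambda$, see Theorem \ref{thm:F}.

\section{The geodesic equation}

The material of this section is essentially contained in \cite{M}, \cite{S}, \cite{D1}. We include the proofs in order to fix the signs.

Put $d^cf=-df\circ J$. The Riemannian metric is $\omega(\cdot,J\cdot)$, and the Hamiltonian vector field of $f$ is $X_f=J\nabla f$. Thus
$$\iota_{\nabla f}\,\omega=d^cf,\qquad \iota_{X_f}\omega=-df,\qquad \{f,g\}=\omega(X_f,X_g)=X_fg .$$
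Lie derivatives are denoted by $L_X$. Integrability of $J$ means that $L_{JX}J=JL_XJ$ for all vector fields $X$. A path $\varphi_t$, $0\le t\le1$, is always assumed smooth on $[0,1]\times M$. Along a path, gradients and norms are taken with respect to $\omega_{\varphi_t}$. The Mabuchi metric is $\|\dot\varphi\|^2=\int\dot\varphi^2\omega_\varphi^n$, and a path of K\"ahler potentials is a {\it geodesic} if
$$\mathcal G(\varphi):=\ddot\varphi-|\nabla\dot\varphi|^2=0 .$$

Let $\Sigma$ be a Riemann surface with local coordinate $t+is$. For a smooth real function $\varphi$ on $\Sigma\times M$ consider the form $\Omega_\varphi=\omega+dd^c\varphi$ on $\Sigma\times M$ and the equation
$$\Omega_\varphi\ge0,\qquad \Omega_\varphi^{n+1}=0. \leqno{\rm (MA)}$$
At a point where $\Omega_\varphi$ is positive along $M$, take $w\in TM$ and put $\zeta=\partial_t+w$. Expanding $dd^c\varphi$, we get
\begin{equation}\label{Omega}
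\Omega_\varphi(\zeta,J\zeta)=(\partial_t^2+\partial_s^2)\varphi-|v|^2+|w+v|^2,\qquad
v=\nabla\partial_t\varphi-J\nabla\partial_s\varphi .
\end{equation}
We regard a path as a function on $\{0\le t\le1\}\times M$ that is independent of $s$. Then the right hand side of \eqref{Omega} equals $\mathcal G(\varphi)+|w+\nabla\dot\varphi|^2$. So a path of K\"ahler potentials is a geodesic if and only if it satisfies (MA).

\begin{lem}\label{moser}
Let $\varphi_t$ be a path in $\cH$, and let $\Gamma_t$ be diffeomorphisms of $M$ such that $\dot\Gamma_t=-\nabla\dot\varphi_t\circ\Gamma_t$. Assume that $\Gamma_0$ is $K$-equivariant and $\Gamma_0^*\omega_{\varphi_0}=\omega$. Put $h_t=\dot\varphi_t\circ\Gamma_t$ and $J_t=\Gamma_t^*J$. Then all $\Gamma_t$ are $K$-equivariant and
$$\Gamma_t^*\omega_{\varphi_t}=\omega,\qquad \dot h_t=\mathcal G(\varphi)\circ\Gamma_t,\qquad \dot J_t=J_tL_{X_{h_t}}J_t ,$$
where $X_{h_t}$ is taken with respect to $\omega$.
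\end{lem}
\begin{proof}
The vector field $Y=-\nabla\dot\varphi_t$ is invariant and $L_Y\omega_{\varphi_t}=-dd^c\dot\varphi_t$. This gives equivariance and the first formula. The second one is the chain rule. Finally, $Y=JX$, where $X$ is the Hamiltonian vector field of $\dot\varphi_t$ for $\omega_{\varphi_t}$. Hence $\dot J_t=\Gamma_t^*(JL_XJ)$, and $\Gamma_t^*X=X_{h_t}$.
\end{proof}

For $\varphi\in\cH$ apply the lemma to the path $t\varphi$ with $\Gamma_0={\rm Id}$, and define
$$\Gamma_\varphi=\Gamma_1,\qquad u_\varphi=\int_0^1\varphi\circ\Gamma_t\,dt\ \in\cA .$$
Since $\Gamma_\varphi$ is equivariant and symplectic, (PC) holds for $\omega_\varphi$ if and only if it holds for $\omega$. We call $u_\varphi$ the {\it Legendre transform} of $\varphi$.

\begin{lem}\label{flat}
Assume {\rm (PC)}. For any path $\varphi_s$ in $\cH$ one has
$$\frac{d}{ds}\Gamma_{\varphi_s}=-\nabla\dot\varphi_s\circ\Gamma_{\varphi_s},\qquad
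\frac{d}{ds}u_{\varphi_s}=\dot\varphi_s\circ\Gamma_{\varphi_s}.$$
Furthermore, $\max(u_\psi-u_\varphi)=\max(\psi-\varphi)$ for $\varphi,\psi\in\cH$.
\end{lem}
\begin{proof}
Consider the family $t\varphi_s$ and its K\"ahler forms $\omega'=\omega_{t\varphi_s}$. Put $a=\varphi_s$, $b=t\dot\varphi_s$, $Y=-\nabla a$, $Z=-\nabla b$, so that $\partial_sa=\partial_tb$. Differentiating $\iota_Y\omega'=-d^ca$ and $\iota_Z\omega'=-d^cb$, we obtain
$$\iota_{\partial_sY-\partial_tZ}\,\omega'=\iota_Zdd^ca-\iota_Ydd^cb,\qquad
\iota_{[Z,Y]}\,\omega'=-L_Zd^ca+\iota_Ydd^cb .$$
The sum of the right hand sides is $-d(d^ca(Z))=d\{a,b\}=0$. Thus $\partial_tZ=\partial_sY+[Z,Y]$.

Let $\Gamma=\Gamma_{s,t}$ be the flow of $Y$ in the variable $t$. The vector field $W=\partial_s\Gamma\circ\Gamma^{-1}$ satisfies the same transport equation $\partial_tW=\partial_sY+[W,Y]$. Both $W$ and $Z$ vanish for $t=0$, so $W=Z$. For $t=1$ this is the first formula. Next,
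$$\partial_s(a\circ\Gamma)=(\partial_sa-\langle\nabla a,\nabla b\rangle)\circ\Gamma=\partial_t(b\circ\Gamma),$$
and integration over $t$ gives the second one.

For the segment $\varphi_s$ from $\varphi$ to $\psi$ we get $u_\psi-u_\varphi=\int_0^1(\psi-\varphi)\circ\Gamma_{\varphi_s}ds$. Let $x$ be a maximum point of $\psi-\varphi$ and $y=\Gamma_\varphi^{-1}(x)$. Then $\nabla\dot\varphi_s(x)=0$, hence $\Gamma_{\varphi_s}(y)=x$ for all $s$. The last assertion follows.
\end{proof}

\section{Invariant flows in complex time}

In this section and the next one we assume (PC). Fix an invariant inner product on the Lie algebra $\mf k$ of $K$, and write $\xi_M$ for the vector field generated by $\xi\in\mf k$.

Let $h\in\cA$. The flow $\Phi_s$ of $X_h$ commutes with $K$ and fixes every function in $\cA$. These functions separate $K$-orbits. As in the proof of Theorem 1 in \cite{AP}, we conclude that
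\begin{equation}\label{orbit}
\Phi_s(x)\in Kx\quad\text{for all }x\in M,\ s\in\R .
\end{equation}
Thus, for a given point $x$, there is a unique $\xi\in\mf k$ orthogonal to the isotropy algebra $\mf k_x$, such that $X_h(x)=\xi_M(x)$. By uniqueness, $\xi$ is fixed by $K_x$. The vector field $Z=X_h-\xi_M$ vanishes at $x$, so we can define an endomorphism $B_h=B_h(x)$ of $T_xM$ by
$$B_h(W(x))=[Z,W](x),$$
where $W$ is any vector field. Since $Z$ preserves $\omega$, we have $B_h\in\mf{sp}(T_xM)$. For fixed $x$, the map $h\mapsto B_h$ is linear and continuous. If $T$ is a $K$-invariant section of ${\rm End}(TM^\C)$, then $L_{\xi_M}T=0$, and therefore
\begin{equation}\label{lie}
(L_{X_h}T)(x)=[B_h(x),T(x)].
\end{equation}
Note that $B_h(x)$ need not be continuous in $x$.

\begin{lem}\label{B}
For fixed $x$, the operators $B_h$, $h\in\cA$, commute with each other and have purely imaginary eigenvalues.
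\end{lem}
\begin{proof}
Let $\xi',Z'$ correspond to $h'\in\cA$. The fields $X_h,X_{h'}$ commute with $K$ and with each other, so $[Z,Z']=[\xi_M,\xi'_M]$. This field vanishes at $x$, hence $[\xi,\xi']\in\mf k_x$. On the other hand, $\langle[\xi,\xi'],\eta\rangle=\langle\xi,[\xi',\eta]\rangle=0$ for all $\eta\in\mf k_x$. Thus $[\xi,\xi']=0$, $[Z,Z']=0$, and $[B_h,B_{h'}]=0$.

For $\eta\in\mf k$ we have $B_h(\eta_M(x))=-[\xi_M,\eta_M](x)$. So $B_h$ preserves $T_x(Kx)$ and acts there as a quotient of $\pm\,{\rm ad}\,\xi$, whose eigenvalues are imaginary. By \eqref{orbit}, the flow of $Z$ maps every $K$-orbit onto itself. In particular, it preserves the distance to $Kx$. Its differential $e^{-sB_h}$ at $x$ is therefore isometric on $T_xM/T_x(Kx)$, and the remaining eigenvalues are imaginary as well.
\end{proof}

We will use the following theorem, see \cite{P}. For real $K$-modules $V,V'$ of finite dimension, the smooth equivariant maps $V\to V'$ form a finitely generated module over the smooth invariant functions on $V$. Embed $M$ equivariantly in some $V$. Then ${\rm End}(TM^\C)$ is an invariant direct summand of $M\times{\rm End}(V^\C)$, and invariant sections extend to $V$ by averaging. It follows that the invariant smooth sections of ${\rm End}(TM^\C)$ form a finitely generated $\cA^\C$-module.

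\begin{lem}\label{entire}
Let $h\in\cA$, and let $T$ be an invariant smooth section of ${\rm End}(TM^\C)$. Define pointwise
$$T^h(\tau)=e^{\tau B_h}\,T\,e^{-\tau B_h},\qquad \tau\in\C .$$
Then $T^h(\tau)$ is invariant, smooth on $\C\times M$, holomorphic in $\tau$, and equal to $\Phi_\tau^*T$ for real $\tau$. It depends smoothly on parameters if $h$ does. If $h\to0$ in $\cA$, then $T^h(i)\to T$ uniformly on $M$.
\end{lem}
\begin{proof}
Choose generators $T_1,\ldots,T_N$ of our module and write $L_{X_h}T_j=\sum_ka_{jk}T_k$, where $A=(a_{jk})$ is a matrix over $\cA^\C$. By \eqref{lie}, at every point $x$ we have
$$e^{\tau B_h(x)}\,T_j(x)\,e^{-\tau B_h(x)}=\sum_k\bigl(e^{\tau A(x)}\bigr)_{jk}\,T_k(x).$$
The right hand side is invariant, smooth, and holomorphic in $\tau$. As $T$ is a combination of the $T_j$ with coefficients in $\cA^\C$, the same is true for $T^h(\tau)$. Applying \eqref{lie} again, we get $\partial_\tau T^h(\tau)=L_{X_h}T^h(\tau)$. For real $\tau$ the only solution with initial value $T$ is $\Phi_\tau^*T$.

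If $h$ depends on a parameter, we may assume, after extension and cut-off, that the parameter lies in a closed manifold $P$. Then we repeat the argument with the pull-back of ${\rm End}(TM^\C)$ to $P\times M$. Finally, the generators define a surjection of Fr\'echet spaces from $(\cA^\C)^N$ onto our module. By the open mapping theorem, $A$ can be chosen uniformly small when $h$ is close to $0$.
\end{proof}

Let $(V,\omega)$ be a real symplectic vector space of dimension $2n$. The Hermitian form $H(v)=i\omega(v,\bar v)$ on $V^\C$ has signature $(n,n)$. A Lagrangian subspace $\Lambda\subset V^\C$ is called {\it positive} if $H$ is positive definite on $\Lambda$. Such subspaces are exactly the $(-i)$-eigenspaces of the complex structures on $V$ compatible with $\omega$.

\begin{lem}\label{convex}
Suppose that $B\in\mf{sp}(V)$ has purely imaginary eigenvalues. If the Lagrangian subspaces $\Lambda$ and $e^{iB}\Lambda$ are positive, then $e^{itB}\Lambda$ is positive for $0\le t\le1$.
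\end{lem}
\begin{proof}
We begin with the classical fixed point construction of a semidefinite invariant subspace. The $n$-dimensional subspaces of $V^\C$ on which $H\le0$ are the graphs of contractions $\overline\Lambda\to\Lambda$. They form a closed ball, on which $e^{sB}$ acts for $s\in\R$. By Brouwer's theorem, the fixed point sets of $e^{B/2^k}$ are non-empty. They are compact and decreasing, so they have a common point $N$, and $BN\subset N$.

Since $\Lambda$ is positive, $V^\C=\Lambda\oplus N$. Hence $V^\C=e^{\tau B}\Lambda\oplus N$ for all $\tau\in\C$. Let $\pi$ be the projection onto $\Lambda$ along $N$. For $v\in\Lambda\setminus\{0\}$ put
$$v_\tau=e^{\tau B}\pi e^{-\tau B}v .$$
This is the unique vector of $e^{\tau B}\Lambda$ lying in $v+N$, and all non-zero vectors of $e^{\tau B}\Lambda$ arise in this way. The map $\tau\mapsto v_\tau-v\in N$ is holomorphic and $H\le0$ on $N$. Therefore $H(v_\tau)$ is superharmonic.

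The operators $e^{sB}$, $s\in\R$, preserve $H$, so $H(v_\tau)>0$ on the boundary of the strip $0\le{\rm Im}\,\tau\le1$. By the assumption on the eigenvalues, $H(v_\tau)$ has polynomial growth in this strip. The Phragm\'en--Lindel\"of principle gives $H(v_\tau)\ge0$ in the strip, and the strong minimum principle makes the inequality strict.
\end{proof}

\section{Multiplicity free actions}

Let $\Lambda_x\subset T_xM^\C$ be the $(-i)$-eigenspace of $J$. For $u\in\cA$ put $\Lambda^u_x=e^{iB_u(x)}\Lambda_x$, and let
$$\cU=\{u\in\cA\ :\ \Lambda_x^u\ \text{is positive for all }x\in M\}.$$

\begin{prop}\label{U}
The set $\cU$ is open and convex in $\cA$, and $0\in\cU$.
\end{prop}
\begin{proof}
By Lemma \ref{B}, $\Lambda_x^{u+th}=e^{itB_h}\Lambda_x^u$. Thus Lemma \ref{convex} shows that, for each $x$, the set of operators $B_u(x)$ with $\Lambda_x^u$ positive is convex. For $u\in\cU$ the section $T=J^u(i)$ is smooth, and $\Lambda^{u+h}$ is the $(-i)$-eigenbundle of $T^h(i)$. So openness follows from the last assertion of Lemma \ref{entire}.
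\end{proof}

\begin{lem}\label{transport}
Let $J_t$ be a smooth family of invariant almost complex structures with $J_0=J$, and let $h_t$ be a path in $\cA$. Put $u_t=\int_0^th_s\,ds$. Then $\dot J_t=J_tL_{X_{h_t}}J_t$ if and only if $\Lambda^{u_t}$ is the $(-i)$-eigenbundle of $J_t$ for all $t$.
\end{lem}
\begin{proof}
Fix $x$ and put $B=B_{h_t}(x)$. By \eqref{lie}, the equation at $x$ reads $\dot J_t=J_t[B,J_t]$. Let $v(t)$ be a smooth curve with $(J_t+i)v=0$. Then $\dot J_tv=-(J_t+i)\dot v$ and $J_t[B,J_t]v=-i(J_t+i)Bv$. Hence
$$(\dot J_t-J_t[B,J_t])\,v=-(J_t+i)(\dot v-iBv).$$
A real endomorphism is zero if it vanishes on the $(-i)$-eigenspace of $J_t$. So the equation holds if and only if these eigenspaces are carried into each other by the solutions of $\dot v=iB_{h_t}v$. Since the $B_{h_t}$ commute, the solutions are $v(t)=e^{iB_{u_t}}v(0)$.
\end{proof}

\begin{theorem}\label{thm:leg}
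Assume {\rm (PC)}. The Legendre transform $\varphi\mapsto u_\varphi$ is a bijection of $\cH$ onto the open convex set $\cU$. This map and its inverse take smooth families to smooth families. It is an isometry for the Mabuchi metric on $\cH$ and the metric of $L^2(M,\omega^n)$ on $\cU$. A path in $\cH$ is a geodesic if and only if its Legendre transform is affine in $t$.
\end{theorem}
\begin{proof}
By Lemmas \ref{moser} and \ref{transport}, $\Lambda^{u_\varphi}$ is the $(-i)$-eigenbundle of $\Gamma_\varphi^*J$. This complex structure is compatible with $\omega=\Gamma_\varphi^*\omega_\varphi$, so $u_\varphi\in\cU$. Injectivity follows from the last assertion of Lemma \ref{flat}.

We now construct the inverse. Let $u\in\cU$. Then $tu\in\cU$ for $0\le t\le1$ by Proposition \ref{U}. The subspaces $\Lambda^{tu}_x$ form the $(-i)$-eigenbundle of $J^u(it)$, which is invariant and smooth in $(t,x)$ by Lemma \ref{entire}. Being positive, they define a smooth family $J_t$ of invariant almost complex structures compatible with $\omega$. The Nijenhuis tensor of $J^u(\tau)$ is holomorphic in $\tau$. It vanishes for real $\tau$, when $J^u(\tau)$ is a pull-back of $J$, and so it vanishes for all $\tau$. Thus $\Lambda^{tu}$ is involutive, i.e., $J_t$ is integrable. By Lemma \ref{transport},
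$$\dot J_t=J_tL_{X_u}J_t=L_{J_tX_u}J_t .$$

Let $\Psi_t$ be the flow of $V_t=-J_tX_u$ with $\Psi_0={\rm Id}$. It is equivariant, and the last formula shows that $\Psi_t^*J_t=J$. Hence $\Psi_t^*\omega$ is a K\"ahler form on $(M,J)$. The field $V_t$ is the gradient of $u$ for $(\omega,J_t)$, so
$$\frac d{dt}\Psi_t^*\omega=\Psi_t^*\,d\iota_{V_t}\omega=dd^c(u\circ\Psi_t).$$
Therefore $\Psi_t^*\omega=\omega_{\varphi_t}$, where
\begin{equation}\label{inverse}
\varphi_t=\int_0^tu\circ\Psi_s\,ds\ \in\cH .
\end{equation}
The isotopy $\Psi_t^{-1}$ is generated by $-\Psi_t^*V_t=-\nabla\dot\varphi_t$. By Lemma \ref{flat} it coincides with $\Gamma_{\varphi_t}$, and $\frac d{dt}u_{\varphi_t}=\dot\varphi_t\circ\Psi_t^{-1}=u$. Thus $u_{\varphi_1}=u$.

The definition of $u_\varphi$ and the formula \eqref{inverse} depend smoothly on parameters, the latter by Lemma \ref{entire}. For any path in $\cH$, Lemmas \ref{moser} and \ref{flat} give
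\begin{equation}\label{second}
\frac d{dt}u_{\varphi_t}=\dot\varphi_t\circ\Gamma_{\varphi_t},\qquad
\frac{d^2}{dt^2}u_{\varphi_t}=\mathcal G(\varphi)\circ\Gamma_{\varphi_t}.
\end{equation}
Since $\Gamma_\varphi^*\omega_\varphi^n=\omega^n$, the remaining assertions follow.
\end{proof}

\begin{theorem}\label{thm:geod}
Assume {\rm (PC)}. Any two points of $\cH$ are joined by a unique smooth geodesic in $\cH$. Moreover, let $\Sigma$ be a compact connected Riemann surface with non-empty smooth boundary. Then every smooth family $\partial\Sigma\to\cH$ extends to a smooth family $\Sigma\to\cH$ satisfying {\rm (MA)}.
\end{theorem}
\begin{proof}
The geodesic is the inverse image of the segment joining the two Legendre transforms.

For the second assertion, take the Legendre transform of the boundary values and extend it harmonically in the variable $z\in\Sigma$. We get a smooth family $u(z)\in\cA$. For each $x$, the operator $B_{u(z)}(x)$ is the mean of its boundary values with respect to the harmonic measure. These values lie in a convex subset of a finite-dimensional space, namely, the one considered in the proof of Proposition \ref{U}. Hence $u(z)\in\cU$, and $u(z)=u_{\varphi(z)}$ for a smooth family $\varphi(z)\in\cH$.

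In \eqref{Omega} we have $|v|^2=|\nabla\partial_t\varphi|^2+|\nabla\partial_s\varphi|^2$, because the mixed term is a multiple of $\{\partial_t\varphi,\partial_s\varphi\}=0$. By \eqref{second},
$$(\partial_t^2+\partial_s^2)\varphi-|v|^2=\bigl((\partial_t^2+\partial_s^2)u\bigr)\circ\Gamma_\varphi^{-1}=0 .$$
So $\Omega_\varphi$ is semipositive and has a kernel at every point.
\end{proof}

\medskip
\noindent
{\it Remark}\, For toric manifolds, $-u_\varphi$ is the change of the usual symplectic potential, and $\cU$ corresponds to its strict convexity. In that case the linearization of harmonic maps into $\cH$ is due to Y.Rubinstein and S.Zelditch \cite{RZ}.

\section{Invariant functions that do not commute}

We no longer assume (PC). The following comparison principle is standard.

\begin{lem}\label{comp}
Let $\psi$ be a path satisfying {\rm (MA)}, and let $E\subset[0,1]\times M$ be a compact domain. Let $\psi'$ be smooth on $E$, with $\omega_{\psi'_t}>0$ and $\mathcal G(\psi')\ge0$. If $\psi'\le\psi$ on the boundary of $E$ in $\R\times M$, then $\psi'\le\psi$ on $E$.
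\end{lem}
\begin{proof}
Otherwise $\psi'+ct(t-1)-\psi$ has an interior maximum for small $c>0$. At this point $\Omega_\psi\ge\Omega_{\psi'}+2c\,dt\wedge ds$. The right hand side is positive definite by \eqref{Omega}, which contradicts (MA).
\end{proof}

\begin{lem}\label{analytic}
The real analytic functions are dense in $\cA$. The potentials $\varphi$ for which $\omega_\varphi$ is real analytic are dense in $\cH$.
\end{lem}
\begin{proof}
On a compact real analytic manifold, analytic functions are dense in the smooth ones, and the sheaf of analytic functions has no first cohomology, see \cite{Gr}. The action of $K$ is analytic, so averaging preserves analyticity. This proves the first assertion.

The differences of local potentials $\rho_j$ of $\omega_\varphi$ are pluriharmonic, hence analytic. So there are analytic functions $\rho'_j$ with the same differences, and the $\rho_j-\rho_j'$ define a smooth function $\rho$ on $M$. Approximate $\rho$ by an analytic function $\rho''$. Then $\omega_\varphi+dd^c(\rho''-\rho)$ is analytic, and it remains to average over $K$.
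\end{proof}

\begin{theorem}\label{thm:no}
Suppose that {\rm (PC)} fails. Then every non-empty open set $O\subset\cH$ contains two potentials that are not joined by any smooth path satisfying {\rm (MA)}. In particular, they are not joined by a smooth geodesic, invariant or not.
\end{theorem}
\begin{proof}
We construct an analytic geodesic and then perturb one of its ends.

\smallskip
{\it Step 1. The analytic geodesic.}
Changing the base point and using Lemma \ref{analytic}, we may assume that $0\in O$ and that $\omega$ is analytic. There are analytic functions $p,q\in\cA$ and a point $x_0$ such that
$$p(x_0)=q(x_0)=0,\qquad (X_qp)(x_0)=1 .$$
By the Cauchy--Kovalevskaya theorem, the equation $\ddot\varphi=|\nabla\dot\varphi|^2$ with $\varphi_0=0$, $\dot\varphi_0=pq$ has an analytic solution for small $t$. It is invariant by uniqueness. Rescaling $t$, we obtain for every small $a>0$ a geodesic $\varphi_t\in O$, $0\le t\le1$, with $\varphi_0=0$ and initial velocity $h=apq$. Put $X=X_h$, and let $\Phi_s$ be the flow of $X$.

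Choose coordinates $y$ centered at $x_0$ and a ball $D=\{|y|\le r\}$. Since $X_{pq}(x_0)=0$, we can take $a$ so small that
\begin{equation}\label{small}
\bigl|X^2(|y|^4)\bigr|\le|y|^4\quad\text{on }D .
\end{equation}
We also require that $a\notin\pi\mathbb Q$.

Let $\Gamma_t$ be the isotopy of Lemma \ref{moser} with $\Gamma_0={\rm Id}$. Then $\dot\varphi_t\circ\Gamma_t=h$ and $(\Gamma_t)_*X=J\nabla\dot\varphi_t$. As $dh(x_0)=0$, we have $\Gamma_t(x_0)=x_0$ and $\nabla\dot\varphi_t(x_0)=0$. For each $x\in M$ the map
$$t+is\mapsto(t+is,\ \Gamma_t\Phi_{-s}x)$$
is holomorphic. Indeed, its partial derivatives are $\zeta=\partial_t-\nabla\dot\varphi$ and $J\zeta$. By \eqref{Omega}, $\Omega_\varphi(\zeta,J\zeta)=0$.

Let $\psi=\varphi+\eta$ be another path, and put $\delta(t,x)=\eta_t(\Gamma_tx)$. Restricting $dd^c\eta$ to the above strips, we get
\begin{equation}\label{leaf}
(\partial_t^2+X^2)\,\delta=\Omega_\psi(\zeta,J\zeta)\circ\Gamma_t .
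\end{equation}
Where $\omega_{\psi_t}>0$, formula \eqref{Omega} turns this into
\begin{equation}\label{lin}
(\partial_t^2+X^2)\,\delta=\bigl(\mathcal G(\psi)+|\beta|^2\bigr)\circ\Gamma_t,\qquad
\beta=d^c\dot\eta-\iota_{\nabla\dot\varphi}\,dd^c\eta .
\end{equation}
Here $\nabla\dot\varphi$ refers to $\omega_{\varphi_t}$ and $|\beta|$ to $\omega_{\psi_t}$. If $\delta$ vanishes to order $k$ at $x_0$ for all $t$, then $\beta=O(|y|^{k-1})$.

\smallskip
{\it Step 2. The perturbation.}
Let $\gamma(\sigma)$ be the integral curve of $X_q$ with $\gamma(0)=x_0$. Then $q\circ\gamma=0$, and for some $\sigma_0>0$ we have $\sigma/2\le p(\gamma(\sigma))\le2\sigma$ on $[0,\sigma_0]$. Take a smooth function $\chi:\R\to[0,1]$ that vanishes near $0$ and equals $1$ on $[\sigma_0/4,2\sigma_0]$. Shrink $D$ so that $\chi(p)=0$ on $D$. For small $\epsilon>0$ the potential
$$\psi_1=\varphi_1-\epsilon\,\chi(p)\circ\Gamma_1^{-1}$$
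is in $O$. We claim that, for $\epsilon$ small enough, no smooth path $\psi$ from $0$ to $\psi_1$ satisfies (MA). Assume the contrary. Then the corresponding function $\delta$ has boundary values
$$\delta(0,\cdot)=0,\qquad \delta(1,\cdot)=-\epsilon\chi(p).$$

\smallskip
{\it Step 3. The function $\delta$ is not flat at $x_0$.}
By \eqref{leaf}, $\delta(t,\Phi_sx)$ is a bounded subharmonic function on the strip. Comparing it with its Poisson integral, we get $\delta\le0$ and
$$\delta(\tfrac12,x)\le-\epsilon\int_{\R}\frac{\chi(p(\Phi_sx))}{2\cosh\pi s}\,ds .$$
Along $\gamma$ we have $X=apX_q$. So $\Phi_s$ moves the parameter $\sigma$ with a speed between $a\sigma/2$ and $2a\sigma$. Starting from $\sigma<\sigma_0/2$, the trajectory reaches $\sigma_0/2$ in time at most $(2/a)\log(\sigma_0/2\sigma)$. After that, $\chi(p)=1$ along the trajectory for time at least $(\log2)/2a$. Therefore
\begin{equation}\label{upper}
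\delta(\tfrac12,\gamma(\sigma))\le-c\,\sigma^{2\pi/a}\qquad(0<\sigma<\sigma_0/2)
\end{equation}
with some $c>0$.

\smallskip
{\it Step 4. The function $\delta$ vanishes to order four at $x_0$.}
On $[0,1]\times D$ put $\delta'=-\kappa\cos(2t-1)\,|y|^4$, where $\kappa>0$. Let $\psi'_t=\varphi_t+\delta'(t,\Gamma_t^{-1}(\cdot))$ on $E=\{(t,\Gamma_ty):y\in D\}$. By \eqref{small},
$$(\partial_t^2+X^2)\,\delta'\ge3\kappa\cos(1)\,|y|^4 .$$
For small $\kappa$ the forms $\omega_{\psi'_t}$ are positive, and the term $|\beta|^2$ in \eqref{lin} is at most $C\kappa^2|y|^6$, with $C$ independent of $\kappa$. So we can fix $\kappa$, independently of $\epsilon$, such that $\mathcal G(\psi')\ge0$.

Lemma \ref{comp}, applied to $\varphi-\epsilon$ on $[0,1]\times M$, gives $\delta\ge-\epsilon$. If $\epsilon\le\kappa\cos(1)\,r^4$, it follows that $\delta'\le\delta$ for $|y|=r$. The same inequality holds for $t=0,1$, where $\delta=0$ on $D$. Applying Lemma \ref{comp} on $E$, we obtain
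$$-\kappa|y|^4\le\delta\le0\quad\text{on }[0,1]\times D .$$

\smallskip
{\it Step 5. The contradiction.}
Expand $\delta$ in $y$ at $x_0$, and let $\delta_k(t,y)$ be the homogeneous term of lowest degree that is not identically zero. It exists by \eqref{upper}, and $k\ge4$ by Step 4. In particular, $\omega_{\psi_t}>0$ near $x_0$, and so $\mathcal G(\psi)=0$ there. The right hand side of \eqref{lin} is then $O(|y|^{2k-2})$. Since $2k-2>k$, we get
$$\partial_t^2\delta_k+X_0^2\,\delta_k=0,\qquad \delta_k(0,\cdot)=\delta_k(1,\cdot)=0,$$
where $X_0$ is the linear part of $X$ at $x_0$.

This linear part is the map $w\mapsto a\,(dp(w)X_q+dq(w)X_p)$ on $T_{x_0}M$. It has eigenvalue $a$ on $X_q$, eigenvalue $-a$ on $X_p$, and vanishes on ${\rm Ker}\,dp\cap{\rm Ker}\,dq$. Thus $X_0$ acts diagonalizably on polynomials, with eigenvalues $ja$, $j\in\mathbb Z$. Every coefficient $f(t)$ of $\delta_k$ in an eigenbasis satisfies $f''+j^2a^2f=0$ and $f(0)=f(1)=0$. As $a\notin\pi\mathbb Q$, this forces $f=0$. Hence $\delta_k=0$, contrary to its definition.
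\end{proof}

\section{Spherical manifolds and antiholomorphic involutions}

From now on $K$ is connected and the action is Hamiltonian, with an equivariant moment map $m:M\to\mf k^*$. The manifold $M$ is called {\it spherical} if a Borel subgroup of $K^\C$ has an open orbit on it. On the set of principal orbits, the fields $X_f$, $f\in\cA$, span the $\omega$-orthogonal spaces to the orbits. So (PC) means that these orbits are coisotropic. By the equivalence theorem of A.Huckleberry and T.Wurzbacher \cite{HW}, this holds if and only if $M$ is spherical, and if and only if the map $M/K\to\mf k^*/K$ induced by $m$ is injective. In that case $M$ is projective.

A {\it Weyl involution} is an involutive automorphism $\theta$ of $K$ that acts by inversion on some maximal torus.

\begin{theorem}\label{thm:sph}
Any two $K$-invariant K\"ahler potentials on $M$ are joined by a smooth geodesic if and only if $M$ is spherical. Suppose that $M$ has an antiholomorphic involution $\mu$ with $\mu(kx)=\theta(k)\mu(x)$, where $\theta$ is a Weyl involution. Then these conditions hold if and only if $\mu$ maps every $K$-orbit onto itself.
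\end{theorem}
\begin{proof}
The first assertion follows from Theorems \ref{thm:geod} and \ref{thm:no}. The second one is the compact analogue of Theorem 2 in \cite{AP}. Sphericity does not depend on the K\"ahler form, so we can replace $\omega$ by $(\omega-\mu^*\omega)/2$ and assume that $\mu^*\omega=-\omega$.

If $\mu$ preserves the orbits, then it fixes all functions in $\cA$. It also changes the sign of the Poisson bracket, and (PC) follows.

Conversely, let $M$ be spherical. Normalize $m$ by $\int m\,\omega^n=0$. The map $x\mapsto-m(\mu x)\circ\theta$ is another moment map with zero mean, so it equals $m$. The map $\alpha\mapsto-\alpha\circ\theta$ permutes the coadjoint orbits and is the identity on the dual of a Cartan subalgebra. Hence it preserves each coadjoint orbit. Thus $m(x)$ and $m(\mu x)$ have the same image in $\mf k^*/K$, and $\mu x\in Kx$.
\end{proof}

\medskip
\noindent
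{\it Remark}\, The geodesics are smooth, for example, for ${\rm U}(n)$ acting on the manifold of complete flags in $\C^{n+1}$, or diagonally on a product of two Grassmannians in $\C^n$. An open orbit of $K^\C$ is not enough. The group ${\rm SL}_2(\C)$ has an open orbit on the projective space of binary cubics, but its Borel subgroup has dimension two. So Theorem \ref{thm:no} applies to this action of ${\rm SU}(2)$.

\medskip

Finally, let $M$ be spherical, and let $\omega$ be the curvature form of a $K$-equivariant Hermitian holomorphic line bundle $\mathcal L$. Our normalization is such that the metric $|\cdot|^2e^{-2\varphi}$ has curvature form $\omega_\varphi$. Let $\nabla$ now denote the Chern connection. We fix $m$, including its sign, by Kostant's formula for the action of $\xi\in\mf k$ on sections of $\mathcal L^k$:
\begin{equation}\label{kostant}
\xi\cdot\sigma=-\nabla_{\xi_M}\sigma+ik\,m(\xi)\,\sigma .
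\end{equation}
Choose a Cartan subalgebra $\mf t\subset\mf k$ and a Borel subalgebra $\mf b\supset\mf t^\C$ of $\mf k^\C$. We identify $\mf k^*/K$ with the dominant chamber in $\mf t^*\subset\mf k^*$, and denote by $\bar m(x)$ the image of $m(x)$.

The $K$-module $H^0(M,\mathcal L^k)$ is multiplicity free. Following \cite{AP}, we attach to its irreducible submodule with highest weight $\lambda$ the invariant function
$$F_{k,\lambda}=\sum_j|\sigma_j|^2,$$
where $\{\sigma_j\}$ is a unitary basis of this submodule. The quotients $\lambda/k$ are dense in the polytope $\bar m(M)$, see \cite{B}. The next formula extends the description of toric symplectic potentials by norms of monomials, see \cite{SZ}. It is of the same kind as the Chebyshev transform of D.Witt Nystr\"om \cite{WN}.

\begin{theorem}\label{thm:F}
Let $\varphi\in\cH$ and $x\in M$. Suppose that $k\to\infty$ along a sequence, $\lambda_k$ is a highest weight of $H^0(M,\mathcal L^k)$, and $\lambda_k/k\to\bar m(x)$. Then
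$$u_\varphi(x)=-\lim\ \frac1{2k}\log\frac{\int_MF_{k,\lambda_k}\,e^{-2k\varphi}\,\omega^n}{\int_MF_{k,\lambda_k}\,\omega^n}.$$
\end{theorem}
\begin{proof}
Let $\sigma$ be a highest weight vector of weight $\lambda_k$. By the orthogonality relations, the average of $|\sigma|^2$ over $K$ is proportional to $F_{k,\lambda_k}$. Put $\rho_t=|\sigma|^2e^{-2kt\varphi}$, and let $\nu_{k,t}$ be the probability measure proportional to $\rho_t\,\omega^n$. Since $\varphi$ is invariant, we have to find the limit of
$$\int_0^1dt\int_M\varphi\,d\nu_{k,t}.$$

Let $m_t$ be the moment map given by \eqref{kostant} for the metric $|\cdot|^2e^{-2t\varphi}$, and let $\Gamma_t=\Gamma_{t\varphi}$. Then $m_t\circ\Gamma_t$ and $m$ are moment maps for $\omega$, so they differ by a constant. At a maximum point of $\varphi$ the two connections agree, and this point is fixed by $\Gamma_t$. Hence $m_t\circ\Gamma_t=m$.

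For $\xi\in\mf b$ we have $\xi\cdot\sigma=i\lambda_k(\xi)\sigma$, where elements of $\mf k^*$ are extended $\C$-linearly. Let $v$ be the $(1,0)$-part of the complex vector field $\xi_M$, and put $f=m_t(\xi)-\lambda_k(\xi)/k$. Since $\sigma$ is holomorphic, \eqref{kostant} gives $v\rho_t=ikf\rho_t$. Multiply this equality by $\bar f$ and integrate by parts against $\omega^n$. We obtain $\int|f|^2d\nu_{k,t}\le C/k$, with $C$ independent of $k$.

As $\mf b+\overline{\mf b}=\mf k^\C$, it follows that every weak limit of the $\nu_{k,t}$ is supported on $m_t^{-1}(\bar m(x))$. This set is contained in the orbit $K\Gamma_t(x)$, on which $\varphi$ is constant. Therefore $\int\varphi\,d\nu_{k,t}\to\varphi(\Gamma_tx)$ for each $t$. By dominated convergence, our limit is $\int_0^1\varphi(\Gamma_tx)\,dt=u_\varphi(x)$.
\end{proof}

\begin{thebibliography}{CTW}
\bibitem[AP]{AP} D. Akhiezer, A. P\"uttmann, Antiholomorphic involutions of spherical complex spaces, Proc. Amer. Math. Soc. 136 (2008), 1649--1657
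\bibitem[B]{B} M. Brion, Sur l'image de l'application moment, Lecture Notes in Math. 1296, Springer 1987, 177--192
\bibitem[BLU]{BLU} D. Burns, E. Lupercio, A. Uribe, The exponential map of the complexification of Ham in the real-analytic case, preprint, 2013
\bibitem[C]{C} X. X. Chen, The space of K\"ahler metrics, J. Differential Geom. 56 (2000), 189--234
\bibitem[CTW]{CTW} J. Chu, V. Tosatti, B. Weinkove, On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics, Ann. PDE 3 (2017), Paper 15
\bibitem[Da]{Da} T. Darvas, Morse theory and geodesics in the space of K\"ahler metrics, Proc. Amer. Math. Soc. 142 (2014), 2775--2782
\bibitem[DL]{DL} T. Darvas, L. Lempert, Weak geodesics in the space of K\"ahler metrics, Math. Res. Lett. 19 (2012), 1127--1135
\bibitem[De]{De} T. Delcroix, K\"ahler geometry of horosymmetric varieties, and application to Mabuchi's K-energy functional, J. Reine Angew. Math. 763 (2020), 129--199
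\bibitem[D1]{D1} S. K. Donaldson, Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics, Amer. Math. Soc. Transl., Ser. 2, vol. 196 (1999), 13--33
\bibitem[D2]{D2} S. K. Donaldson, K\"ahler geometry on toric manifolds, and some other manifolds with large symmetry, Handbook of geometric analysis, No. 1, Int. Press 2008, 29--75
\bibitem[Gr]{Gr} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, Ann. of Math. 68 (1958), 460--472
\bibitem[Gu]{Gu} D. Guan, On modified Mabuchi functional and Mabuchi moduli space of K\"ahler metrics on toric bundles, Math. Res. Lett. 6 (1999), 547--555
\bibitem[Hu]{Hu} J. Hu, An obstacle for higher regularity of geodesics in the space of K\"ahler potentials, Int. Math. Res. Not. (2021)
\bibitem[HW]{HW} A. T. Huckleberry, T. Wurzbacher, Multiplicity-free complex manifolds, Math. Ann. 286 (1990), 261--280
\bibitem[LV]{LV} L. Lempert, L. Vivas, Geodesics in the space of K\"ahler metrics, Duke Math. J. 162 (2013), 1369--1381
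\bibitem[M]{M} T. Mabuchi, Some symplectic geometry on compact K\"ahler manifolds I, Osaka J. Math. 24 (1987), 227--252
\bibitem[MN]{MN} J. M. Mour\~ao, J. P. Nunes, On complexified analytic Hamiltonian flows and geodesics on the space of K\"ahler metrics, Int. Math. Res. Not. (2015), 10624--10656
\bibitem[P]{P} V. Po\'enaru, Singularit\'es $C^\infty$ en pr\'esence de sym\'etrie, Lecture Notes in Math. 510, Springer 1976
\bibitem[RZ]{RZ} Y. A. Rubinstein, S. Zelditch, Bergman approximations of harmonic maps into the space of K\"ahler metrics on toric varieties, J. Symplectic Geom. 8 (2010), 239--265
\bibitem[S]{S} S. Semmes, Complex Monge--Amp\`ere and symplectic manifolds, Amer. J. Math. 114 (1992), 495--550
\bibitem[SZ]{SZ} J. Song, S. Zelditch, Bergman metrics and geodesics in the space of K\"ahler metrics on toric varieties, Anal. PDE 3 (2010), 295--358
\bibitem[WN]{WN} D. Witt Nystr\"om, Transforming metrics on a line bundle to the Okounkov body, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 1111--1161
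\end{thebibliography}
\end{document}
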